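\documentclass[12pt]{article}
\usepackage{hyperref}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Topological invariance of the normal form\\ near an elliptic fixed point\\ of a generic area-preserving map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the formal invariants of a generic real-analytic area-preserving map at a non-resonant elliptic fixed point are topological invariants. If a homeomorphism conjugates such a map with any analytic area-preserving map which is not formally linearisable, then the two Birkhoff normal forms coincide to all orders, up to a rescaling of the action. This holds for every irrational rotation number and for a twist with any finite order of degeneracy. For Bruno rotation numbers the restriction on the normal form of the second map is not needed.
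\end{abstract}

\section{Introduction}

The motion near an elliptic periodic orbit of a Hamiltonian system with two degrees of freedom is governed by an area-preserving map with an elliptic fixed point. Normal form theory attaches an infinite sequence of numbers to this map. The first few of them decide stability and bifurcations. This paper asks whether the others have any effect on the qualitative picture of the motion.

Let $F$ be a real-analytic area-preserving map defined near the origin of $\mathbb R^2$. Suppose that $F(0)=0$ and that $DF(0)$ is the rotation by an angle $\alpha$. We use the symplectic polar coordinates given by $x+iy=\sqrt{2I}e^{i\varphi}$. If $\alpha/2\pi$ is irrational, a formal canonical substitution brings $F$ to the Birkhoff normal form~\cite{SM}
\begin{equation}\label{Eq:bnf}
(I,\varphi)\mapsto(I,\varphi+\omega(I)),\qquad \omega(I)=\alpha+a_1I+a_2I^2+\cdots .
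\end{equation}
The series $\omega$ is a complete formal invariant. For resonant $\alpha$, complete sets of formal invariants were found by Gelfreich and Gelfreikh, first for a non-degenerate twist \cite{GG2009} and then for a degenerate twist and its two-parameter unfoldings \cite{GG2013}. These sets are also infinite. Yet the bifurcations of the normal forms are described in \cite{GG2013} by model Hamiltonians with at most four terms.

The contrast is even sharper for (\ref{Eq:bnf}). Let $\omega$ and $\hat\omega$ be convergent series with the same $\alpha$, both increasing for small $I>0$. The corresponding maps are conjugated by the homeomorphism
\begin{equation}\label{Eq:flex}
(I,\varphi)\mapsto(\hat\omega^{-1}(\omega(I)),\varphi).
\end{equation}
Thus the topology of the normal form retains only $\alpha$ and the sign of the twist. Naishul \cite{Naishul} proved that $\alpha$ is a topological invariant of the original map too. To our knowledge, no other part of $\omega$, apart from that sign, was known to be one.

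A generic map is far from its normal form. It has transverse homoclinic orbits in every neighbourhood of the origin \cite{Zehnder}, its dynamics is universal \cite{GT}, and the series $\omega$ diverges \cite{Krikorian}. We show that this complexity removes the flexibility expressed by (\ref{Eq:flex}): \emph{for a generic analytic map, the whole series $\omega$ is a topological invariant, up to a rescaling of $I$.}

The closest earlier results concern saddles. Palis \cite{Palis} found that a heteroclinic tangency makes a ratio of logarithms of multipliers topologically invariant. Under an irrationality condition, de Melo \cite{deMelo} and Posthumus \cite{Posthumus} showed that a tangency forces the conjugacy to be smooth along separatrices, and in the homoclinic case to preserve the multipliers. The moduli found by Gonchenko and Shilnikov \cite{GS} for conservative heteroclinic cycles involve the first Birkhoff coefficients of the saddles. Examples with infinitely many moduli are discussed in \cite{HMT}. We use the method of Palis, de Melo and Posthumus, and adapt it to generic maps, which have no tangencies between separatrices of periodic orbits.

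The main difficulty is to pass from saddles to the elliptic point. Homoclinic orbits stay in very thin zones, and KAM curves separate these zones from the origin and from each other. We show that the topological conjugacy produces an analytic conjugacy of the separatrix maps in such a zone. Analytic continuation then yields one number, a ratio of two contour integrals, which is close to $-\omega''/\omega'^2$ at the resonance. A sequence of zones determines $\omega$.

The results are stated in Section~\ref{Se:results}. Section~\ref{Se:islands} describes chains of islands of high order. In Section~\ref{Se:rigidity} we prove the invariance under an explicit condition on these chains, and in Section~\ref{Se:generic} we show that the condition is generic.

\section{Topological invariance of normal forms\label{Se:results}}

Let $\alpha/2\pi$ be irrational, and let $F_0$ be any real-analytic area-preserving germ at the origin whose linear part is the rotation by $\alpha$. Fix $N\ge3$ and $r_0>0$. Let $\mathcal B$ be the Banach space of real series
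\[
S(x,Y)=\sum_{j+l\ge N}S_{jl}x^jY^l,\qquad \|S\|=\sum|S_{jl}|r_0^{j+l}<\infty .
\]
The equations $X=x-\partial_YS$, $Y=y+\partial_xS$ define an area-preserving germ $C_S:(x,y)\mapsto(X,Y)$. We set
\[
F_S=F_0\circ C_S .
\]
These maps have a common jet of order $N-2$. Every analytic area-preserving germ with this jet has this form for a sufficiently small $r_0$.

Two germs $F$ and $G$ which fix the origin are called \emph{topologically conjugate} if $h\circ F=G\circ h$ for a germ $h$ of an orientation-preserving homeomorphism with $h(0)=0$. We do not assume that $h$ preserves area or has any regularity. Objects associated with $G$ carry a hat.

\begin{theorem}\label{Thm:main}
There is a residual set $\mathcal G\subset\mathcal B$ with the following property. Let $S\in\mathcal G$, and let $G$ be any real-analytic area-preserving germ topologically conjugate to $F=F_S$. Then the origin is an elliptic point of $G$ with the same angle $\alpha$. If $\hat\omega$ is not constant, there is $\kappa>0$ such that
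\begin{equation}\label{Eq:main}
\hat\omega(\kappa I)=\omega(I)
\end{equation}
as formal series. In particular, $F$ and $G$ are formally conjugate.
\end{theorem}

Recall that $\alpha/2\pi$ is a Bruno number if the denominators of its convergents satisfy $\sum q_j^{-1}\log q_{j+1}<\infty$. Almost every number has this property.

\begin{theorem}\label{Thm:bruno}
If $\alpha/2\pi$ is a Bruno number and $S\in\mathcal G$, then (\ref{Eq:main}) holds for every real-analytic area-preserving germ topologically conjugate to $F_S$.
\end{theorem}

Both theorems are deduced from Proposition~\ref{Pro:criterion} in Section~\ref{Se:baire}.

The factor $\kappa$ is unavoidable, since $h$ may be a dilation. By (\ref{Eq:flex}), genericity of $F$ cannot be omitted. No genericity or closeness to $F$ is required of $G$.

If $a_1\ne0$, the theorems say that all ratios $a_j/a_1^j$ are topological moduli. As $F_0$ and $N$ are arbitrary, they also apply inside each stratum of maps with a degenerate twist. For example, if $a_1=0$ and $a_2\neq0$, which is the degeneracy of the twist studied in \cite{GG2013}, then $G$ has the same degeneracy and the same numbers $a_j/|a_2|^{j/2}$.

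We do not treat resonant $\alpha$. We also do not know whether $\hat\omega$ can be constant when the Bruno condition fails.

\section{Chains of islands of high order\label{Se:islands}}

Let $\omega(I)=\alpha+aI^m+\cdots$ with $a\ne0$. A reflection of the plane changes the signs of $\alpha$ and $a$, so we assume $a>0$. Consider a sequence of convergents $p/q$ of $\alpha/2\pi$ with
\[
q\to\infty,\qquad \delta=2\pi p/q-\alpha>0 .
\]
Then $q=O(\delta^{-1/2})$. Asymptotic notation in this section refers to this sequence, and we pass to subsequences freely. A quantity is \emph{negligible} if it is $O(\delta^{nq})$ for every $n$. For example, $e^{-1/\delta}$ is negligible. The sign $\approx$ means equality up to a negligible term.

Fix a large integer $M$. Constants may depend on $M$, and $M'$ stands for various exponents which tend to infinity with $M$.

\subsection{Model Hamiltonians}

We write $\Phi^t_H$ for the flow of $\dot\varphi=\partial_IH$, $\dot I=-\partial_\varphi H$, and $O_n$ for terms of order at least $n$ in $(x,y)$. After an analytic canonical substitution, $F=\Phi^1_B\circ C$, where $B(I)$ is a polynomial, $B'=\omega+O(I^{M-1})$, and $C=\mathrm{id}+O_{2M-1}$. Reparametrise the isotopy $t^{-1}C(t\,\cdot)$ to be stationary near $t=0,1$ and compose it with $\Phi_B^t$. This represents $F$ as the time-one map of
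\[
H=B(I)+R(x,y,t),\qquad R=O_{2M},
\]
where $R$ is smooth and 1-periodic in $t$, and holomorphic in a fixed ball.

We use a standard formula of the Lie method. Let $K,K_1,\bar R$ be independent of $t$ and let
\begin{equation}\label{Eq:homol}
\partial_t\chi+\{\chi,K_1\}=R-\bar R .
\end{equation}
The substitution $\Phi^1_\chi$, computed with $t$ frozen, takes $K+R$ to $K+\bar R+R_+$, where
\begin{equation}\label{Eq:lie}
R_+=\int_0^1\{K-K_1+(1-s)\bar R+sR,\chi\}\circ\Phi^s_\chi\,ds .
\end{equation}

Define $I_0\asymp\delta^{1/m}$ by $B'(I_0)=\alpha+\delta$, and put
\[
\tau=B''(I_0)\asymp\delta^{1-1/m},\quad \theta=\varphi-2\pi pt/q,\quad K^0=B(I)-B(I_0)-(\alpha+\delta)(I-I_0).
\]

\begin{proposition}\label{Pro:aver}
On the domain $|I-I_0|<\delta^3$, $|\mathrm{Im}\,\theta|<\frac25\log(1/I_0)$, a canonical substitution which is $O(\delta^{M'})$-close to the identity brings the Hamiltonian to the form $K(I,\theta)$ plus a negligible term. The substitution is 1-periodic in $t$ for fixed $\varphi$. The function $K$ is $2\pi/q$-periodic in $\theta$, and $K=K^0+O(\delta^{M'})$.
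\end{proposition}

\begin{proof}
This is Neishtadt's averaging \cite{Neishtadt}. In the variables $\iota=(I-I_0)/\delta^3$ and $\theta$ the Hamiltonian is $\delta^{-3}K^0+\delta^{-3}R$, and it has period $q$ in $t$. If $|\iota|<2$ and $|\mathrm{Im}\,\theta|<\frac25\log(1/I_0)+1$, then $|x|+|y|=O(I_0^{1/10})$. So the first term is $O(\delta^3)$ and the second is $O(\delta^{M'})$.

Solve (\ref{Eq:homol}) with $K_1=0$, where $\bar R$ is the time average of the remainder and $\chi$ has zero average. Then $|\chi|=O(q|R|)$. Reduce the domain by $\delta$. The Cauchy estimates and (\ref{Eq:lie}) show that the remainder is multiplied by $O(\delta^3q\delta^{-2})=O(\delta^{1/2})$. After $\lfloor1/\delta\rfloor$ steps it is negligible, and the sum of all corrections is $O(\delta^{M'})$. Every step respects the symmetries $(\theta,t)\mapsto(\theta+2\pi,t)$ and $(\theta,t)\mapsto(\theta-2\pi p/q,t+1)$. This gives the periodicity statements.
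\end{proof}

For $|I-I_0|<\delta^3/2$ we have $\partial_I^2K=\tau(1+o(1))$. Let $I_*(\theta)$ solve $\partial_IK=0$. Then, for $|I-I_0|<\delta^3/4$,
\begin{equation}\label{Eq:morse}
K=V(\theta)+\zeta^2,\qquad \zeta=\sqrt{\tau/2}\,(I-I_*(\theta))(1+o(1)),
\end{equation}
where $\zeta$ is holomorphic and is univalent in $I$. We add a constant to $K$ so that $\max V=0$ on the real axis, and put $\|V\|=-\min V$. Because of the width of the strip, the coefficients of $e^{ilq\theta}$, $l\ne0$, in $K$, $I_*$ and $V$ are bounded by
\begin{equation}\label{Eq:harm}
\varrho^{|l|},\qquad \varrho=\delta^{0.39q/m}.
\end{equation}

A sequence of numbers $\Omega$ is an \emph{admissible scale} if $\delta^q\le\Omega\le\delta^{cq}$ for some $c>0$, and $q^4\tau\|V\|=O(\Omega^2)$. For such a scale we put
\begin{equation}\label{Eq:scale}
\psi=q\theta,\qquad I=I_*(\theta)+\frac{\Omega}{q^2\tau}J,
\end{equation}
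and take $\Omega t/q$ as the new time. The Hamiltonian becomes $\tilde K=q^4\tau K/\Omega^2$ plus a negligible term of period $\Omega$. The Fourier coefficients of the scaled potential are bounded, and are at most $\delta^{-3q}\varrho^{|l|}$. So along a subsequence
\[
\tilde K\to K_\infty=\tfrac12J^2+V_\infty(\psi)
\]
on compact subsets of $\mathbb C^2$, where $V_\infty$ is a trigonometric polynomial. In these coordinates
\begin{equation}\label{Eq:nearid}
F^q=\mathrm{id}+\Omega\,(X_{K_\infty}+o(1)),
\end{equation}
where $X_{K_\infty}$ is the Hamiltonian vector field. Choose $n_0$ with $pn_0=-1\pmod q$. In terms of the original time, $(\psi,J,t)$ and $(\psi+2\pi,J,t+n_0)$ represent the same point of the extended phase space.

A \emph{$(p,q)$-orbit} is an orbit of period $q$ with rotation number $p/q$ about the origin. We consider only orbits in a fixed small neighbourhood of the origin.

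\begin{proposition}\label{Pro:locate}
For any admissible scale, the periodic orbits with rotation number $p/q$ and period at most $\delta^{-2q}$ lie in a region $|J|\le\mathrm{const}$. A hyperbolic $(p,q)$-orbit has multipliers $e^{\pm\eps}$ with $0<\eps\le\delta^{cq}$ for some $c>0$.
\end{proposition}

\begin{proof}
At some moment the trajectory satisfies $\dot\varphi=\alpha+\delta$. Since $\dot\varphi=B'(I)+O(I^{M-1})$, at that moment $I-I_0=O(\delta^{M'})$. As long as the trajectory stays in the domain of (\ref{Eq:morse}), the change of $K$ over one period is negligible. As $\|V\|=O(\varrho)$, it never leaves this domain. In the averaged coordinates $\dot\theta=0$ at some moment, and there $\zeta\approx0$. Hence $\zeta^2\le\|V\|$ along the trajectory, up to a negligible term. This bounds $J$.

In the variational equation, $\partial_I^2K=O(1)$ and the other second derivatives are $O(\varrho\delta^{-C})$. Scaling the variation of $I$ by $\sqrt\varrho$ shows that the multipliers are $1+O(q\sqrt\varrho\,\delta^{-C})$.
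\end{proof}

We call a hyperbolic $(p,q)$-orbit $O$ a \emph{strong saddle} if $\eps>\delta^{q/(3m)}$.

\begin{proposition}\label{Pro:model}
Suppose that $F$ has a strong saddle $O$ for each $q$ of the sequence.
\begin{itemize}
\item[(a)] The scale $\Omega=\eps$ is admissible. After a shift of $\psi$ we have $V_\infty=\cos\psi-1$, and $O$ tends to $\psi=J=0$.
\item[(b)] Let $h$ conjugate $F$ with an analytic area-preserving germ $G$. Then $G$ is elliptic with the same $\alpha$. Suppose that $\hat\omega$ is not constant and that $h(O)$ has the same multipliers as $O$. Then $\eps$ is admissible for $G$, the potential $\hat V_\infty$ has a single maximum per period, $\hat V_\infty''=-1$ there, and $h(O)$ tends to this maximum.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The scale $\Omega=\max\{\eps,q^2\sqrt{\tau\|V\|}\}$ is admissible. By (\ref{Eq:nearid}), $O$ tends to a critical point of $V_\infty$, at which $-V_\infty''=\lim\eps^2/\Omega^2$. Whichever number gives the maximum, $V_\infty$ is not constant. Since $0.78>2/3$, we have $q^4\varrho^2/\Omega^2\to0$, so $V_\infty$ has no harmonics with $|l|\ge2$. Its critical points are therefore non-degenerate, and $\Omega\asymp\eps$. This proves (a).

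We record two consequences of (\ref{Eq:nearid}) and Proposition~\ref{Pro:locate}. First, $F$ has exactly two $(p,q)$-orbits. Second, any other periodic orbit with rotation number $p/q$ has period $nq$ with $n\ge c/\eps$. Indeed, successive displacements $d_j$ under $F^q$ satisfy $|d_{j+1}-d_j|\le C\eps|d_j|$, so their sum cannot vanish if $d_0\neq0$ and $n\eps$ is small.

(b) For the lift of $G$ to the covering of the punctured plane which corresponds under $h$ to the lift of $F$, the orbits $h(O)$ have rotation numbers $p/q$. They tend to the origin. So the action of $DG(0)$ on rays has rotation number $\alpha/2\pi$, and $DG(0)$ is conjugate in $SL(2,\mathbb R)$ to the rotation by $\alpha$. The leading coefficient of $\hat\omega-\alpha$ is positive, because $\dot\varphi=\alpha+\delta$ somewhere on the trajectory of $h(O)$. Thus the preceding constructions apply to $G$, possibly with a different $m$.

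Take $\Omega=\max\{\eps,q^2(\hat\tau\|\hat V\|)^{1/2}\}$. As in (a), $\hat V_\infty$ is not constant. The level lines of $\hat K_\infty$ just below zero are closed in the $(\psi,J)$-plane, and their periods tend to infinity. Choose one at which the period $T$ has non-zero derivative, and let $n=\lfloor T/\Omega\rfloor$. Near this line $G^{nq}$ converges in $C^1$ to a twist map which fixes the line pointwise. In action-angle variables, the points whose angle is unchanged by $G^{nq}$ form a closed curve. By preservation of area this curve meets its image, which gives a fixed point of $G^{nq}$. It is not fixed by $G^q$, by (\ref{Eq:nearid}). Applying $h^{-1}$ we get $n\ge c/\eps$. Hence $\Omega\asymp\eps$, and we may take $\Omega=\eps$.

Each local extremum of $\hat V_\infty$ is a zero of the vector field with non-zero index, and so produces a $(p,q)$-orbit. There are only two such orbits. Thus there is one maximum and one minimum per period. Finally, $h(O)$ tends to a critical point with $\hat V''_\infty=-1$.
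\end{proof}

\subsection{The separatrix map}

In the rest of this section the map is either $F$ or $G$ from Proposition~\ref{Pro:model}, the scale is $\Omega=\eps$, and the maximum of the potential is at $\psi=0$. Two separatrices of $K_\infty$ join adjacent saddles. We call the one with $J>0$ the \emph{upper loop}. For $e>0$, let $T(e)$ be the time in which $\psi$ increases by $2\pi$ along the upper component of $\{\tilde K=e\}$.

We need Moser's normal form at a saddle \cite{Moser} on a domain independent of $q$. Uniform versions go back to \cite{FS}; here is the short argument in our setting. Let $E=uv$, and consider $\mathcal K(E)+R(u,v,t)$ on a polydisc, where $|\mathcal K'-1|<1/4$ and $R$ is small and has period at most one. Split $R=\sum R_l$ so that $(u\partial_u-v\partial_v)R_l=lR_l$. Let $\bar R(E)$ be the time average of $R_0$. With $K=K_1=\mathcal K$, equation (\ref{Eq:homol}) becomes
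\[
\partial_t\chi_l+l\mathcal K'\chi_l=R_l\quad(l\ne0),\qquad \partial_t\chi_0=R_0-\bar R .
\]
It has periodic solutions with $|\chi_l|\le C|R_l|$. Since $R_l$ vanishes to order $|l|$, the Schwarz lemma gives $|\chi|\le C|R|/d$ after the radius is reduced by $d$. Then $|R_+|\le Cd^{-3}|R|^2$. The iteration with geometrically decreasing $d$ converges on half of the polydisc. It eliminates $R$ by a substitution $\mathrm{id}+O(|R|)$ and changes $\mathcal K$ by $O(|R|)$.

Start with Moser's coordinates for $K_\infty$. Apply this procedure first to the autonomous perturbation $\tilde K-K_\infty$, and then to the negligible remainder. We obtain canonical coordinates on a fixed polydisc around a point $O_0$ of the saddle orbit, in which
\begin{equation}\label{Eq:moser}
F^q(u,v)=(ue^{\eps k(E)},ve^{-\eps k(E)}),\qquad k=\mathcal K',\quad \mathcal K(0)=0,\quad k(0)=1 .
\end{equation}
They differ negligibly from the normalising coordinates of $\tilde K$. We choose the signs so that the upper loop leaves along $u>0$ and returns along $v>0$.

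Introduce outgoing coordinates $(s,E)$ by $u=e^{k(E)s}$, and incoming coordinates by $v=e^{-k(E)s}$. In both, $F^q$ is the shift $s\mapsto s+\eps$. For $E>0$ the change from incoming to outgoing coordinates is
\begin{equation}\label{Eq:pass}
\Pi(s,E)=\bigl(s+k(E)^{-1}\log E,\;E\bigr).
\end{equation}

\begin{proposition}\label{Pro:sep}
The transition along the upper loop by $F^n$, where $n=n_0\pmod q$, has the form
\begin{equation}\label{Eq:sep}
(s,E)\mapsto\bigl(s+n\eps/q+\Theta(s,E),\;E+\Psi(s,E)\bigr).
\end{equation}
The functions $\Theta,\Psi$ are independent of $n$, are $\eps$-periodic in $s$, and are holomorphic and uniformly bounded on a fixed neighbourhood of $\mathbb R\times[-e_0,e_0]$. There $\Psi\approx0$ and $\Theta\approx\Theta_0(E)$. On compact subsets of $(0,e_0]$,
\begin{equation}\label{Eq:period}
T(\mathcal K(E))\approx-\Theta_0(E)-k(E)^{-1}\log E .
\end{equation}
For each real $E$ the function $\Psi(\cdot,E)$ has a real zero.
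\end{proposition}

\begin{proof}
The flow of $\tilde K$, in its own normalising coordinates, preserves $E$ and increases $s$ with unit speed. Its transition map has the form (\ref{Eq:sep}) with $\Psi=0$ and $\Theta=\Theta_0(E)$, and composition with $\Pi$ gives (\ref{Eq:period}). The transition between fixed parts of the charts takes a bounded scaled time, so the true transition differs negligibly on a fixed complex domain. It commutes with $F^q$. This gives the periodicity and the extension to all $s$.

For the last claim, consider the loop $\{u=r,\ uv=E\}$ in the extended phase space, with $r>0$ fixed and the scaled time $t$ running over $\mathbb R/\eps\mathbb Z$. The flow carries it to a loop in $\{v=r\}$, on which $uv=E_1(t)$ takes the values $E+\Psi(s,E)$. The integrals of the Poincar\'e--Cartan form over the two loops are equal. Near the periodic orbit this form is $v\,du-\mathcal K\,dt$ plus a closed form, and both loops are homotopic there to the periodic orbit. Hence $\int_0^\eps\mathcal K(E_1(t))\,dt=\eps\mathcal K(E)$, and $E_1(t)=E$ for some $t$.
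\end{proof}

\subsection{Recovering the normal form from the period}

\begin{proposition}\label{Pro:recover}
Let $F$ and $G$ be as in Proposition~\ref{Pro:model}. Suppose that for every large $M$ there are a subsequence and positive numbers $\sigma\asymp1$ such that $\hat T(\sigma e)\approx T(e)$ on a fixed interval of positive $e$. Then (\ref{Eq:main}) holds.
\end{proposition}

\begin{proof}
Use (\ref{Eq:morse}) to write $I$ as a function of $(\zeta,\theta)$. On the level $K=\eta^2$ put
\[
\mathcal T(\eta)=\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{\partial_IK}
=\frac1{2\pi}\int_0^{2\pi}\frac{\partial_\zeta I(\zeta,\theta)}{2\zeta}\,d\theta,
\qquad \zeta=\eta\sqrt{1-V(\theta)/\eta^2}.
\]
Since $V\le0$ and $\delta^4=o(\delta^3\sqrt\tau)$, this function is holomorphic in the disc $|\eta|<2\delta^4$ slit along $i[-\|V\|^{1/2},\|V\|^{1/2}]$. Define
\[
\mathcal R=\oint\mathcal T^3\,d(\eta^2)\Big/\oint\mathcal T^2\,d(\eta^2),
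\]
where the contour goes once around the slit. We evaluate $\mathcal R$ on two contours.

On $|\eta|=\delta^4$ we may replace $K$ by $K^0$ with an error $O(\delta^{M'})$. The integrands become $(B'-\alpha-\delta)^{-2}dI$ and $(B'-\alpha-\delta)^{-1}dI$. Taking residues at $I_0$ gives
\begin{equation}\label{Eq:res}
\mathcal R=-B'''(I_0)/B''(I_0)^2+O(\delta^{M'}).
\end{equation}

In the scaled variables $T=2\pi\eps q^{-2}\mathcal T$, and $\sqrt e$ is a constant multiple of $\eta$. As functions of $\sqrt e$, both $T(e)$ and $\hat T(\sigma e)$ are holomorphic and uniformly bounded on each compact set outside a fixed segment of the imaginary axis. Their difference is negligible on a real interval. By the two-constants theorem it is negligible on a fixed circle surrounding the segment. On this circle $\oint T^2de\to(2\pi)^3i$, because the period for $K_\infty$ is $2\pi(2e)^{-1/2}(1+O(1/e))$ at infinity. The ratio of the integrals is unchanged by a scaling of the energy, and the factor $2\pi\eps q^{-2}\ge\delta^{q}$ is the same for both maps. Hence $\hat{\mathcal R}\approx\mathcal R$.

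Let $I(\delta)$ be the formal Puiseux series with positive leading coefficient which solves $\omega(I)=\alpha+\delta$. Then $I''/I'=-\omega''/\omega'^2$. By (\ref{Eq:res}), the series $I''/I'$ and $\hat I''/\hat I'$ agree up to order $M'$. As $M$ is arbitrary, they are equal. So $\hat I'=\kappa I'$ for a constant $\kappa>0$. Both $I$ and $\hat I$ vanish at zero, whence $\hat I=\kappa I$.
\end{proof}

\section{Rigidity of the conjugacy\label{Se:rigidity}}

Here $h$ conjugates analytic area-preserving maps $F$ and $G$. All orbits under consideration lie in a closed $F$-invariant disc inside the domain of $h$. When $\omega$ is not constant, Moser's twist theorem provides arbitrarily small invariant discs around the origin \cite{SM}.

\subsection{The conjugacy on separatrices}

Let $P$ be a saddle point of period $n_P$. By \cite{Moser}, there are analytic canonical coordinates in which $F^{2n_P}(u,v)=(u\Delta(uv),v/\Delta(uv))$ with $\lambda_P=\Delta(0)>1$. The dynamics extends them to a neighbourhood of any compact segment of either axis.

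An ordered pair $(P,Q)$ of saddles is \emph{almost tangent} if there is $L>1$ such that the following holds for every $j\in\mathbb N$. Some iterate $F^n$, $n\ge1$, sends a point $(u_0,0)$ of the chart of $P$ with $1/L<|u_0|<L$ to a point of the chart of $Q$ with $1/L<|v|<L$, and the first component $\xi(u,v)$ of this iterate satisfies
\begin{equation}\label{Eq:almost}
\partial_u\xi(u_0,0)=0,\qquad d=\tfrac12\partial_u^2\xi(u_0,0)\ne0,\qquad
|\xi(u_0,0)|<\bigl(e^{-n}\min\{1,|d|\}\bigr)^j .
\end{equation}

A basic set is an infinite, transitive, locally maximal hyperbolic set. A basic set $\Lambda$ containing a saddle orbit $O$ is a \emph{rigid set for $O$} if
\begin{itemize}
\item for all periodic points $P,Q\in\Lambda$ on different orbits, the pair $(P,Q)$ is almost tangent and $\log\lambda_P/\log\lambda_Q$ is irrational;
\item all homoclinic orbits of $O$ are transverse.
\end{itemize}

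\begin{proposition}\label{Pro:linear}
Let $O$ have positive multipliers and a rigid set $\Lambda$. Then $h(O)$ is a saddle with the same multipliers, and its homoclinic orbits are transverse. In Moser's coordinates $h$ is linear on each of the four half-axes.
\end{proposition}

\begin{proof}
For a periodic point $P\in\Lambda$, write the spectral radius of $DG^{2n_P}(h(P))$ as $\lambda_P^{c_P}$, where $c_P\ge0$. If $c_P>0$, then $h(P)$ is a saddle. Let $h_P(v)$ be the restriction of $h$ to the stable axis. It satisfies $h_P(\lambda_Pv)=\lambda_P^{c_P}h_P(v)$. So on each half-axis
\[
\log|h_P(v)|=c_P\log|v|+\pi_P(\log|v|),
\]
where $\pi_P$ is continuous and has period $\log\lambda_P$. Similarly, if $c_Q>0$, let $h_Q(u)$ be the restriction to the unstable axis of $Q$, and define $\pi_Q$. We have
\begin{equation}\label{Eq:palis}
\hat v(h(z))=h_P(v(z))(1+o(1)),\qquad \hat u(h(z))=h_Q(u(z))(1+o(1)).
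\end{equation}
The first formula holds as $z$ approaches a compact part of the punctured unstable axis of $P$, and the second as $z$ approaches a compact part of the punctured stable axis of $Q$. To prove the first, iterate $z$ backwards until $|v|$ has a fixed small size, use the uniform continuity of $h$ there, and iterate forwards by $G$. The product of the coordinates is exponentially small in the number of steps, so the nonlinear parts of $\Delta$ and $\hat\Delta$ contribute a factor $1+o(1)$. The second formula is symmetric.

Now take an almost tangent pair and let $j\to\infty$. Denote the right-hand side of the inequality in (\ref{Eq:almost}) by $w^2$. Then $w\to0$. The derivatives of $F^{\pm n}$ and $G^{\pm n}$ up to order three are bounded by $e^{Cn}=w^{o(1)}$. Also $|d|=w^{o(1)}$, and $b=\partial_v\xi(u_0,0)$ satisfies $|b|=w^{o(1)}$. Change signs of coordinates so that $b,d>0$ and $h_P,h_Q$, when defined, are increasing. For $|u-u_0|\le w^{1/3}$ and $v=O(w)$, Taylor's formula gives
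\begin{equation}\label{Eq:fold}
\xi=bv+d(u-u_0)^2(1+o(1))+o(bw).
\end{equation}
In particular, $\xi/(bw)\to+\infty$ on the lateral sides $|u-u_0|=w^{1/3}$. Let $\hat\xi=\hat u\circ G^n$.

\smallskip\noindent{\bf Step 1: $c_P\ge c_Q$.}
We may assume $c_Q>0$. Consider the box $|u-u_0|\le w^{1/3}$, $|v|\le w$, with centre $z_0$. By (\ref{Eq:palis}) and (\ref{Eq:fold}), on its image under $h$ we have $\hat\xi\ge-C(bw)^{c_Q}$. Moreover, $\hat\xi=o((bw)^{c_Q})$ at $h(z_0)$, and $\hat\xi\ge(bw)^{c_Q}$ on the images of the lateral sides.

Move from $G^nh(z_0)$ in the direction of decreasing $\hat u$ until the boundary of the image of the box is reached. This happens within a distance $O((bw)^{c_Q})$, and not on a lateral side. We obtain a point $z$ with $|v(z)|=w$ and
\[
|h(z)-h(z_0)|\le w^{c_Q+o(1)}.
\]
Under $\log(1/w)/\log\lambda_P+O(1)$ iterates of $F^{-2n_P}$ the points $z$ and $z_0$ separate to a fixed distance. Hence so do their images under $h$. All but a bounded number of these iterates lie in any prescribed neighbourhood of $h(P)$. In a small neighbourhood and a suitable norm, the Lipschitz constant of $G^{-2n_P}$ is arbitrarily close to $\lambda_P^{c_P}$. Therefore $|h(z)-h(z_0)|\ge w^{c_P+o(1)}$, and $c_P\ge c_Q$.

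By symmetry, $c_P$ has the same value $c$ for all periodic points of $\Lambda$. The set $h(\Lambda)$ is locally maximal and has positive entropy. By Katok's theorem \cite{Katok}, every neighbourhood of the support of an ergodic measure of positive entropy for a smooth surface diffeomorphism contains a hyperbolic periodic orbit. So $h(\Lambda)$ contains a saddle, and $c>0$.

\smallskip\noindent{\bf Step 2: $\pi_P$ and $\pi_Q$ are constant.}
Fix the sign of $v$. Then
\[
\log\bigl(h_Q(bv)/h_P(v)\bigr)=c\log b+\pi_Q(\log|v|+\log b)-\pi_P(\log|v|).
\]
Suppose that one of the periodic functions is not constant. Their periods are incommensurable. By Kronecker's theorem, the right-hand side comes close to both its supremum and its infimum on every interval of $\log|v|$ of a certain length, independent of $b$. Hence there are $\rho\asymp b^c$ and $v_1<v_2<v_3$ of the chosen sign, with $|v_i|\asymp w$, such that
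\[
h_Q(bv_2)-\rho h_P(v_2)\le-c_0\rho w^c,\qquad
h_Q(bv_i)-\rho h_P(v_i)\ge c_0\rho w^c\quad(i=1,3),
\]
where $c_0>0$ is fixed.

Consider $f=\hat\xi-\rho\hat v$ on the image of the box $|u-u_0|\le w^{1/3}$, $v_1\le v\le v_3$. By (\ref{Eq:palis}) and (\ref{Eq:fold}), $f$ is negative at $h(u_0,v_2)$ and is at least $c_0\rho w^c/2=w^{c+o(1)}$ on the boundary. So it has a negative interior minimum. Move from this minimum parallel to the $\hat v$-axis. The boundary is reached within a distance $O(w^c)$. The gradient vanishes at the starting point, so $f$ increases by at most $w^{2c+o(1)}$. This is a contradiction.

\smallskip\noindent{\bf Step 3: $c=1$.}
Applying Step 2 with a point of $O$ in each role, we see that on each half-axis of $O$ the map $h$ is a constant times the $c$-th power of the coordinate. In particular it is an analytic diffeomorphism on the open half-axes. Take any homoclinic orbit of $O$. It is transverse, so by (\ref{Eq:palis}) the analytic function $\hat u$ on the corresponding unstable arc of $G$ changes sign and vanishes to order exactly $c$. Thus $c$ is an odd integer, and every homoclinic intersection of $h(O)$ has multiplicity $c$.

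Take an unstable arc crossing the stable axis and a stable arc crossing the unstable axis. They have equations $\hat v=W(E)$ and $\hat u=U(E)$, where $E=\hat u\hat v$ and $U,W$ are non-vanishing analytic functions of $E^{1/c}$. The $l$-th image of the first arc under the local map meets the second where
\[
l\log\hat\Delta(E)+\log|E|-\log|U(E)W(E)|=0,\qquad EUW>0 .
\]
For large $l$ there is an exponentially small solution. The derivative of the left-hand side there is $(1+o(1))/E\ne0$. This homoclinic intersection is transverse, so $c=1$.
\end{proof}

\subsection{An analytic conjugacy near a homoclinic orbit}

Equality of multipliers is known to give smoothness of conjugacies on hyperbolic sets of surfaces, see \cite{PR}. We need a holomorphic conjugacy on an open set, and construct it directly. It need not coincide with $h$ away from the separatrices.

\begin{proposition}\label{Pro:analytic}
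Under the assumptions of Proposition~\ref{Pro:linear}, write the return map at $O_0\in O$ as $\mathcal N(u,v)=(u\Delta(E),v/\Delta(E))$. Let $z^-$ and $z^+=F^n(z^-)$ be homoclinic points on the unstable and stable axes. There is a map
\[
\mathcal H(u,v)=(u\,g(E),\;\sigma v/g(E)),
\]
where $g$ is a non-vanishing analytic germ and $\sigma\ne0$ is a constant, such that $\mathcal H=h$ on both axes, $\mathcal H\mathcal N=\hat{\mathcal N}\mathcal H$, and $\mathcal HF^n=G^n\mathcal H$ near $z^-$.
\end{proposition}

\begin{proof}
Let $\Gamma^u=\{v=W(E)\}$ be the unstable arc through $z^+$, and $\Gamma^s=\{u=U(E)\}$ the stable arc through $z^-$. By Proposition~\ref{Pro:linear}, $h$ is analytic on these arcs. Write it as $\hat v=\hat W(E)$, $\hat E=\phi(E)$ on $\Gamma^u$, and as $\hat u=\hat U(E)$, $\hat E=\phi_1(E)$ on $\Gamma^s$. By transversality, $\phi$ and $\phi_1$ have simple zeros at the origin.

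For large $l$ the arc $\mathcal N^l\Gamma^u$ meets $\Gamma^s$ at $E=E_l$, where
\[
\Delta(E_l)^lE_l=(UW)(E_l),\qquad |E_l|\asymp\Delta(0)^{-l}.
\]
Applying $h$ gives $\phi(E_l)=\phi_1(E_l)$, so $\phi=\phi_1$. It also gives
\[
l\,\log\frac{\hat\Delta\circ\phi}{\Delta}(E_l)=\log\frac{E\,\hat U\hat W}{\phi\,UW}(E_l).
\]
Both logarithms are analytic at zero. A meromorphic germ cannot take the value $l$ at $E_l$ for all large $l$, so both vanish identically. It follows that
\[
\mathcal H(u,v)=\bigl(u\,\hat U(E)/U(E),\;v\,\hat W(E)/W(E)\bigr)
\]
takes $E$ to $\phi(E)$, conjugates $\mathcal N$ with $\hat{\mathcal N}$, and equals $h$ on $\Gamma^u$ and $\Gamma^s$. It therefore equals $h$ on all arcs $\mathcal N^l\Gamma^u$ and $\mathcal N^{-l}\Gamma^s$, and by continuity on both axes.

Near $z^-$ the maps $\mathcal HF^n$ and $G^n\mathcal H$ agree at the intersections of $\mathcal N^l\Gamma^u$ with $F^{-n}\mathcal N^{-j}\Gamma^s$. These two families of analytic arcs converge to the unstable axis and to $\Gamma^s$, which are transverse. Apply the identity theorem first along each arc of the first family and then across the family. The two maps coincide near $z^-$.

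The Jacobian of $\mathcal H$ is $\phi'(E)$. Since $F$ and $G$ preserve area, $\phi'(E)=\phi'(E\circ F^n)$. The functions $E$ and $E\circ F^n$ are independent coordinates near $z^-$. Hence $\phi'$ is a constant $\sigma$.
\end{proof}

\subsection{Equality of the normal forms}

\begin{proposition}\label{Pro:criterion}
Let $\omega$ be non-constant. Suppose that $F$ has a sequence of strong saddles with $q\to\infty$, which have rigid sets shrinking to the origin. Then the conclusion of Theorem~\ref{Thm:main} holds for $F$.
\end{proposition}

\begin{proof}
The claim about $\alpha$ is in Proposition~\ref{Pro:model}. Let $\hat\omega$ be non-constant and fix $M$. By Proposition~\ref{Pro:linear}, the results of Section~\ref{Se:islands} apply to both maps with the same $\eps$. We use the coordinates (\ref{Eq:moser}). For each $q$ we compose $h$ with an iterate of $G$ so that $h(O_0)=\hat O_0$. A zero of $\Psi(\cdot,0)$ gives a homoclinic orbit which follows the upper loop once. Apply Proposition~\ref{Pro:analytic} to it.

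We first identify the image of this orbit. To any homoclinic orbit, written as $F^n(u,0)=(0,v)$, assign the number $\vartheta=|uv|e^{n\eps/q}$. It does not depend on the choice of the two points. If the orbit follows the upper loop once, then $\vartheta=e^{-\Theta}\asymp1$. In general, choose $|u|$ and $|v|$ of a fixed small size. Then $n>0$, so $\vartheta$ is bounded below. If $\vartheta$ is bounded above, so is the scaled time $n\eps/q$, and convergence to the flow of $K_\infty$ shows that the orbit follows one of the two loops once. It is the upper loop when $n=n_0$ and the lower loop when $n=-n_0\pmod q$. These residues differ for $q>2$.

The same statements hold for $G$, and $h$ multiplies all numbers $\vartheta$ by $|\sigma|$. Comparing their infima, we get $|\sigma|\asymp1$. Consequently the image of our orbit also follows the upper loop once. In particular, $g(0)>0$ and $\sigma>0$.

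The conjugacy of the local maps gives $\hat k(\sigma E)=k(E)$, and so $\hat{\mathcal K}(\sigma E)=\sigma\mathcal K(E)$. Put $\gamma=k^{-1}\log g$. The map $\mathcal H$ shifts the outgoing coordinate $s$ by $\gamma$, and the incoming one by $\gamma-k^{-1}\log\sigma$. With $E_1=E+\Psi(s,E)$, the conjugacy of the transition maps reads
\begin{align}
\hat\Psi(s+\gamma(E),\sigma E)&=\sigma\Psi(s,E),\label{Eq:c1}\\
\hat\Theta(s+\gamma(E),\sigma E)+\gamma(E)&=\Theta(s,E)+\gamma(E_1)-k(E_1)^{-1}\log\sigma .\label{Eq:c2}
\end{align}
By analyticity and periodicity, these identities hold for all real $s$ and small $E$.

So far the size of the domain of $\gamma$ is unknown. Let $(-e_1,e_1)$ be a fixed interval on which all the other functions are defined. The function $\Psi(\cdot,0)$ has a simple zero, so some Fourier coefficient $\Psi_l(E)$ with $l\ne0$ is not identically zero. By (\ref{Eq:c1}),
\[
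e^{2\pi il\gamma(E)/\eps}=\sigma\Psi_l(E)/\hat\Psi_l(\sigma E).
\]
The right-hand side is meromorphic near $(-e_1,e_1)$. Its modulus is one for small real $E$, and hence on the whole interval. So it has no zeros or poles there, and $\gamma$ extends as a real-analytic function to $(-e_1,e_1)$. Thus (\ref{Eq:c2}) holds for $|E|\le e_1/2$.

For each such $E$ choose $s$ with $\Psi(s,E)=0$. The terms $\gamma(E)$ and $\gamma(E_1)$ cancel, and
\[
\hat\Theta_0(\sigma E)\approx\Theta_0(E)-k(E)^{-1}\log\sigma .
\]
By (\ref{Eq:period}), $\hat T(\sigma e)\approx T(e)$ on a fixed interval. Proposition~\ref{Pro:recover} completes the proof.
\end{proof}

\section{Generic maps\label{Se:generic}}

\subsection{Tangencies of strong saddles}

Analytic perturbations which create tangencies near an elliptic point were constructed in \cite{GT}. We need a tangency for a strong saddle, with $\alpha$ and a finite jet fixed. We add a resonant term, as in \cite{Zehnder}, and show that in the absence of tangencies the number $1/\eps$ could not decrease by more than a constant.

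\begin{proposition}\label{Pro:tangency}
Let $S\in\mathcal B$, and let $F_S$ and $p/q$ be as at the beginning of Section~\ref{Se:islands}. For large $q$ there is a polynomial perturbation of $S$, vanishing to order $q$ and tending to zero in $\mathcal B$, after which the map has a strong $(p,q)$-saddle with a non-transverse homoclinic orbit. These saddles tend to the origin.
\end{proposition}

\begin{proof}
{\bf Step 1: a family with varying multiplier.}
Let $A\cos(q\theta+\psi_0)$, with $0\le A\le2\varrho$, be the first harmonic of $V$ for $F_S$. Express the function $\sqrt{2I}e^{i\varphi}$ of the Birkhoff coordinates through the variables $(x,Y)$ of $C_S$, and let $Z$ be its Taylor polynomial of order $2M$. Put
\[
\beta=\delta^{0.51q/m},\qquad S_1=\beta(2I_0)^{-q/2}\,\mathrm{Re}\,(e^{i\psi_0}Z^q),\qquad F_\nu=F_{S+\nu S_1}.
\]
Then $\|S_1\|\le(C\delta^{0.01/m})^q\to0$.

Since $\varrho^2=o(\beta)$, the scale $\Omega=q^2\sqrt{\tau(A+\beta)}$ is admissible for $F_S$. Let
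\[
\varsigma=(A+\nu\beta)/(A+\beta),
\]
and allow complex $\nu$ with $|\varsigma-1|<1/2$. At integer times, in the averaged coordinates of $F_S$, we have $S_1=\beta(\cos(\psi+\psi_0)+o(1))$ for $|I-I_0|<\delta^3/2$ and bounded $\mathrm{Im}\,\psi$. On this domain
\[
F_S^{-1}F_\nu=\mathrm{id}+X_{\nu S_1}+O((A+\beta)^2\delta^{-C}).
\]
In the variables (\ref{Eq:scale}) this map changes $\psi$ by $o(\Omega/q)$, and changes $J$ by
\[
\frac\Omega q\Bigl(\frac{\nu\beta}{A+\beta}\sin(\psi+\psi_0)+o(1)\Bigr).
\]
Summing over $q$ iterates, we see that $F_\nu^q$ has the form (\ref{Eq:nearid}) with $V_\infty=\varsigma\cos(\psi+\psi_0)$, uniformly in $\varsigma$. Its saddle has $\eps/\Omega\to\sqrt\varsigma$, and by the Cauchy estimate the derivative in $\varsigma$ converges too. So for real $\nu\in[1,5/4]$ the saddle is strong, $\eps(\nu)$ increases, and
\begin{equation}\label{Eq:vary}
\frac1{\eps(1)}-\frac1{\eps(5/4)}\ge\frac{c\beta}{(A+\beta)\Omega}\ge\frac{c'\beta}{q^2\varrho^{3/2}}\to\infty .
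\end{equation}

For $\nu\in[1,5/4]$ the maps $F_\nu$ are uniformly bounded on a fixed ball and have a common jet of order $2M$. Hence the constructions of Section~\ref{Se:islands} apply to them uniformly, and depend continuously on $\nu$. Suppose that all homoclinic orbits of the saddle are transverse for all these $\nu$. We shall contradict (\ref{Eq:vary}).

\smallskip\noindent{\bf Step 2: orbits with two and four rounds.}
A homoclinic orbit which follows the upper loop $r$ times is described by outgoing points $(s_i,E_{i-1})$, $1\le i\le r$, such that
\[
E_0=E_r=0,\qquad E_i=E_{i-1}+\Psi(s_i,E_{i-1}),
\]
and, for $0<i<r$, such that $E_i>0$ and
\begin{equation}\label{Eq:chain}
\eps^{-1}\bigl(s_{i+1}-s_i-\Theta(s_i,E_{i-1})-k(E_i)^{-1}\log E_i\bigr)\in n_0/q+\mathbb Z .
\end{equation}
The zeros of $\Psi(\cdot,0)$ exist and are simple. So
\[
\mu=\min\{\max_s\Psi(s,0),\,-\min_s\Psi(s,0)\}
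\]
is positive and negligible. By the Cauchy estimate,
\begin{equation}\label{Eq:flat}
\Psi(s,E)=\Psi(s,0)+o(\eps|E|).
\end{equation}
Therefore
\begin{equation}\label{Eq:upper}
E_1\le\mu e^{\eps}\quad\text{if }r=2,\qquad E_2\le2\mu e^{\eps}\quad\text{if }r=4 .
\end{equation}

We claim that these bounds are attained up to a factor $e^{O(\eps)}$, and that for $r=4$ we may also require $E_1,E_3=\mu e^{O(\eps)}$. We work on the cylinders $s\in\mathbb R/\eps\mathbb Z$. For a negligible $E_*>0$ consider the band $E_*e^{-6\eps}\le E\le E_*$. Call an arc in the band \emph{short} if it joins the boundary circles and $s$ varies along it by at most $2\eps$. The map $\Pi$ shifts the two circles relative to each other by $6\eps(1+o(1))$. So the image of a short arc under $\Pi^{\pm1}$ makes at least three turns around the cylinder, and meets every short arc in the same band.

Take $E_*=\mu e^{-\eps}$. The image and the preimage of $\{E=0\}$ under (\ref{Eq:sep}) contain short arcs in this band. This gives the orbit with $r=2$. Next, in the $\Pi$-image of the first arc choose a piece which runs from a zero of $\Psi(\cdot,0)$ to a point with $\Psi(s,0)=\mu$, while $s$ varies by at most $\eps$. By (\ref{Eq:flat}), its image under (\ref{Eq:sep}) contains a short arc in the band with upper level $2E_*e^{-6\eps}$. The same construction backwards in time, using a point with $\Psi(s,0)=-\mu$, gives a short stable arc in that band. One more application of $\Pi$ gives the orbit with $r=4$.

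\smallskip\noindent{\bf Step 3: continuation in $\nu$.}
Put $\ell_\nu(E)=(\Theta_0(0)+\log E)/\eps$, where all quantities are taken at $\nu$. Choose a continuous branch $s_*(\nu)$ of zeros of $\Psi(\cdot,0)$. By transversality, each homoclinic orbit can be continued locally in $\nu$.

Suppose that in each consecutive pair $E_{i-1},E_i$ the larger number is at least $3/2$ times the smaller. Then $s_i\ne s_*\pmod\eps$ by (\ref{Eq:flat}). As long as this condition holds, each $s_i-s_*$ stays between two consecutive multiples of $\eps$. The left-hand side of (\ref{Eq:chain}) is constant. Hence each $\ell_\nu(E_i)$, $0<i<r$, changes by at most $3$. In particular the $E_i$ stay away from zero, and by compactness the continuation does not stop.

For $r=2$ the condition always holds. Continue the orbit of Step 2 from $\nu=5/4$ to $\nu=1$ and use (\ref{Eq:upper}). This gives
\[
\ell_1(\mu(1))\ge\ell_{5/4}(\mu(5/4))-O(1).
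\]
Now continue the orbit with $r=4$ from $\nu=1$. For $i=1,3$ we have
\[
\log(E_2/E_i)=\eps(\nu)\bigl(\eps(1)^{-1}\log2+O(1)\bigr)\ge\log2-o(1).
\]
So the condition persists up to $\nu=5/4$, and (\ref{Eq:upper}) gives
\[
\ell_{5/4}(2\mu(5/4))\ge\ell_1(2\mu(1))-O(1).
\]
Adding the two inequalities for $\ell$, we obtain $1/\eps(5/4)\ge1/\eps(1)-O(1)$. This contradicts (\ref{Eq:vary}).
\end{proof}

\subsection{Proof of the theorems\label{Se:baire}}

We use Duarte's conservative version of the Newhouse theorem \cite[Theorem B]{Duarte}; see also \cite[Theorem 4]{Gorodetski}. \emph{Let a smooth one-parameter family of area-preserving maps generically unfold a quadratic homoclinic tangency of a saddle periodic orbit $O$. Then, for parameters arbitrarily close to the critical one, $O$ belongs to a wild basic set $\Lambda$.} Wild means that for every $C^2$-close area-preserving map, some unstable leaf of the continuation of $\Lambda$ is tangent to some stable leaf. The theorem concerns only a neighbourhood of $O$ and of the homoclinic orbit, so it applies to our local maps.

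We also need the usual transversality arguments in $\mathcal B$. To first order, a variation $S_1$ of $S$ composes $F_S$ with the flow of the Hamiltonian $S_1(x,Y(x,y))$. Polynomials from $\mathcal B$ approximate, in any $C^r$ norm on a small disc, every smooth function which vanishes near the origin. So finitely many quantities which can be varied independently by smooth Hamiltonians supported away from the origin can also be varied independently by polynomials. This has three consequences inside a small invariant disc.

\begin{itemize}
\item[(i)] The multipliers of two different saddle orbits vary independently. So the ratio of their logarithms is generically irrational.
\item[(ii)] A Hamiltonian supported near one point of a homoclinic orbit moves one separatrix across the other. By Sard's theorem, applied to compact pieces of the separatrices, all homoclinic orbits of a given saddle are generically transverse.
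\item[(iii)] Let $\Lambda$ be a basic set or a saddle orbit, with a tangency between an unstable and a stable leaf. Let $P,Q\in\Lambda$ be periodic. Then an arbitrarily small perturbation in $\mathcal B$ creates a quadratic tangency between the unstable manifold of the orbit of $P$ and the stable manifold of the orbit of $Q$, and this tangency unfolds generically in a family in $\mathcal B$.
\end{itemize}
To see (iii), note that the orbit of tangency lies outside $\Lambda$ and accumulates only on $\Lambda$. Hamiltonians supported near one of its points vary freely the 2-jet of the distance between the two leaves. So this jet is a local diffeomorphism on a three-parameter polynomial family. The two leaves are $C^2$-limits of arcs of the manifolds of the orbits of $P$ and $Q$, uniformly in the parameters. By a degree argument, the jet for nearby arcs takes a value $(0,0,d)$ with $d\ne0$ at a small value of the parameters. The unfolding is obtained as in (ii).

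\medskip
\begin{proof}[Proof of Theorem~\ref{Thm:main}]
The coefficients $a_l$ are polynomials in the Taylor coefficients of $S$. For large $l$, adding a multiple of $(x^2+Y^2)^{l+1}$ to $S$ changes $a_l$. Hence on an open dense subset of $\mathcal B$ the series $\omega$ is not constant and its order $m$ takes the least possible value. The sign of $a$ is locally constant there, and by reflection it suffices to treat $a>0$.

Let $\mathcal G_j$ consist of those $S$ in this subset for which $F_S$ has a strong saddle with $q>j$ and with a rigid set inside the disc of radius $1/j$. We show that every non-empty open set contains a non-empty open set $\mathcal U$ in which $\mathcal G_j$ is residual. It follows that $\mathcal G_j$ is residual in $\mathcal B$.

By the twist theorem we may shrink the given open set so that all its maps have an invariant disc which lies in the disc of radius $1/j$ and contains a fixed neighbourhood of the origin. Apply Proposition~\ref{Pro:tangency}, then (iii), and then Duarte's theorem. Being a strong saddle is an open condition. We obtain an open set $\mathcal U$ on which a strong saddle $O$ with $q>j$ belongs to a wild basic set $\Lambda$. This set lies in the invariant disc, since it lies in the closure of the unstable manifold of $O$.

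Fix periodic points $P,Q\in\Lambda$ on different orbits. Locally in $\mathcal U$ choose their Moser coordinates continuously, and choose $L$ so large that the segments in the definition of an almost tangent pair contain fundamental domains of the local separatrices. For each exponent in (\ref{Eq:almost}), the existence of $n$ and $u_0$ is an open condition, since the critical point of $\xi(\cdot,0)$ is non-degenerate. It is dense by (iii), since an exact quadratic tangency satisfies it. So $(P,Q)$ is almost tangent on a residual subset of $\mathcal U$. There are countably many pairs. Together with (i) and (ii), this shows that $\Lambda$ is a rigid set for $O$ on a residual subset of $\mathcal U$.

Put $\mathcal G=\bigcap_j\mathcal G_j$. For $S\in\mathcal G$, Proposition~\ref{Pro:criterion} applies to $F_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:bruno}]
R\"ussmann \cite{Russmann} proved that an analytic area-preserving germ with a Bruno rotation number and a linear normal form is analytically conjugate to a rotation. But the periodic orbits $h(O)$ of $G$ accumulate at the origin. Hence $\hat\omega$ is not constant, and Theorem~\ref{Thm:main} gives (\ref{Eq:main}).
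\end{proof}

\end{document}
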